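\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\scp}[1]{\langle#1\rangle}
\newcommand{\ux}{\underline{\xi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rm}{\mathbb{R}^m}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Dirichlet spectrum and convex cylinders]{The endpoint of the Dirichlet spectrum and critical determinants of convex cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
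For $m\geq 2$ and a norm on $\Rm$ with unit ball $K$, the Dirichlet spectrum is an interval whose right endpoint is determined by the critical determinant of the cylinder $K\times[-1,1]$. For $m=2$, a theorem of Chalk, Rogers and Yeh from 1948 says that the cylinder and its base have the same critical determinant. We determine, up to a logarithm, how far apart the two can be in general: the largest possible ratio lies between $cm$ and $Cm\log m$. Among norms within a factor $4$ of a Euclidean norm its exact order is $m$. Consequently, the longest Dirichlet spectrum of a norm of critical determinant one ends at $1+(1+o(1))(\log m)/m$. We prove a more general result for systems of linear forms. It shows that the product formula for critical determinants considered by Cassels fails by an almost exponential factor. The main step is a rigidity property of the lattices admissible for a body of Voronoi type.
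\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J13, 11H06, 11H31}

\section{Dirichlet spectrum and convex cylinders} \label{intro}

By a \emph{body} we mean a compact convex set with non-empty interior that is symmetric about the origin. Let $K\subseteq\Rm$ be a body and $|.|_K$ the norm with unit ball $K$. For $\ux\in\Rm$ put
\[
\psi_{\ux}(Q)=\min\{|q\ux-\underline{p}|_K:\; q\in\Z,\ 1\leq q\leq Q,\ \underline{p}\in\Z^m\},\qquad
\Theta_K(\ux)=\limsup_{Q\to\infty}Q^{1/m}\psi_{\ux}(Q).
\]
The number $\Theta_K(\ux)$ is the Dirichlet constant of $\ux$, and
\[
\mathbb{D}_m(K)=\{\Theta_K(\ux):\ux\in\Rm\}
\]
is the Dirichlet spectrum of the norm. Akhunzhanov and Shatskov~\cite{as} found that it is an interval for the Euclidean plane. Schleischitz~\cite{sch} proved that it equals $[0,1]$ for the maximum norm in every dimension $m\geq2$, and that it contains an initial interval for a large class of other norms. Agin and Weiss~\cite[Theorem~1]{aw} then showed that for $m\geq 2$ and every body $K$
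\begin{equation} \label{eq:aw}
\mathbb{D}_m(K)=[0,\theta(K)],
\end{equation}
where $\theta(K)$ is the Dirichlet constant of almost every vector. What remains to be understood is the endpoint $\theta(K)$, that is, the optimal constant in Dirichlet's Theorem for the given norm.

This is a question in the geometry of numbers. A lattice is \emph{$K$-admissible} if it has no non-zero point in the interior of $K$. The \emph{critical determinant} $\Delta(K)$ is the least determinant of a $K$-admissible lattice of full rank. Write $I=[-1,1]$. Dani's correspondence gives
\begin{equation} \label{eq:dani}
\theta(K)=\Delta(K\times I)^{-1/m},
\end{equation}
see~\cite[\S~3]{aw} and~\cite[\S~2]{kr}. If $L$ is $K$-admissible, then $L\times\Z$ is admissible for the cylinder $K\times I$. Hence
\[
R(K):=\frac{\Delta(K)}{\Delta(K\times I)}\geq 1 .
\]
In geometric terms, $R(K)$ is the lattice packing density of the cylinder divided by that of its base.

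The question whether $R(K)=1$ goes back to the 1940s. Mahler~\cite{mahler} proved equality for the disc. Chalk and Rogers~\cite{cr}, and independently Yeh~\cite{yeh}, proved it for all planar bodies. Woods~\cite{woods} settled the three-dimensional ball. For non-convex star domains equality may fail, see Davenport and Rogers~\cite{dr}. The planar theorem accounts for the endpoint in~\cite{as}, and it is the basis of the work of Kleinbock and Rao~\cite{kr} on Dirichlet improvable pairs.

More generally, Cassels~\cite{cassels} raised the question whether
\begin{equation} \label{eq:cassels}
\Delta(K\times K')=\Delta(K)\Delta(K')
\end{equation}
for all bodies $K,K'$. Recently Gargava~\cite{gar} disproved \eqref{eq:cassels} by means of a rotated $E_8$ lattice, which gains about $9.67\%$ over the product packing. His factors are four-dimensional, so the example gives no information on $R(K)$. We are not aware of a published body with $R(K)>1$.

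\section{Determination of the largest endpoint} \label{main}

We show that $R(K)$ can grow linearly with the dimension, and essentially no faster. Let $d(K)$ be the Banach--Mazur distance from $K$ to the Euclidean ball, that is, the least $d$ with $\mathcal{E}\subseteq K\subseteq d\mathcal{E}$ for some centered ellipsoid $\mathcal{E}$. Implied constants are absolute unless a subscript indicates otherwise.

\begin{theorem} \label{A}
Let $m\geq 2$. As $K$ ranges over the bodies in $\Rm$, the values of $R(K)$ fill an interval $[1,R_m]$, and
\[
m\ll R_m\ll m\log m .
\]
The maximum of $R(K)$ over the bodies with $d(K)\leq 4$ is of exact order $m$.
\end{theorem}

For the Dirichlet spectrum the logarithm only affects a lower order term. We scale norms so that $\Delta(K)=1$, as is the case for the maximum norm.

\begin{corollary} \label{spec}
Let $m\geq2$. The Dirichlet spectra $\mathbb{D}_m(K)$ of the bodies $K\subseteq\Rm$ with $\Delta(K)=1$ are precisely the intervals $[0,\theta]$ with $1\leq\theta\leq\theta_m$, where
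\[
\theta_m=1+\frac{\log m+O(\log\log m)}{m},\qquad m\to\infty .
\]
\end{corollary}

By the theorem of Chalk, Rogers and Yeh we have $\theta_2=1$. Thus all normalized planar norms have the same spectrum $[0,1]$, whereas in high dimension the spectrum depends on the norm.

The values above $1$ are of a different nature from those constructed in~\cite{sch}. There the Dirichlet constant is realized along $Q=q-1$, where $q$ is the denominator of an extremely good rational approximation. If $\ux$ is rational with large least denominator $q$, then $\Z^m+\Z\ux$ is a lattice of determinant $1/q$. So $\psi_{\ux}(q-1)\leq q^{-1/m}$ whenever $\Delta(K)=1$, and this mechanism cannot produce a constant above $1$. Similarly, the critical lattices of a cylinder over a planar body are shears of product lattices $L\times\Z$, as long as the base is not a parallelogram~\cite{kr}. For the bodies that we construct, such lattices miss the critical determinant by a factor of order $m$.

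Theorem~\ref{A} follows from the case $k=1$ of the next result. For $k\geq1$ put
\[
R^{(k)}(K)=\frac{\Delta(K)}{\Delta(K\times I^k)} .
\]

\begin{theorem} \label{B}
There are absolute constants $c,C,m_0>0$ with the following properties.
\begin{itemize}
\item[(i)] If $m\geq 2$ and $1\leq k\leq m$, then every body $K\subseteq\Rm$ satisfies
\[
R^{(k)}(K)\leq\Big(Cm\cdot\min\big\{\log m,\ \sqrt{d(K)^2+k}\,\big\}\Big)^k .
\]
\item[(ii)] If $m\geq m_0$ and $1\leq k\leq m/(\log m)^4$, then there is a body $K\subseteq\Rm$ with $d(K)\leq4$ and
\[
R^{(k)}(K)\geq\Big(\frac{cm}{\sqrt{k}}\Big)^k .
\]
\end{itemize}
\end{theorem}

Claim (i) is a short consequence of Banaszczyk's transference theorems. The substance of the paper is claim (ii), which requires a lower bound for the determinant of \emph{every} $K$-admissible lattice. Since critical determinants depend continuously on the body, the bodies in (ii) may be replaced by smooth and strictly convex ones, at the cost of an arbitrarily small change in the constants.

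\section{Cartesian products and systems of linear forms} \label{prod}

\subsection{The product formula}

Since $\Delta(I^k)=1$, Theorem~\ref{B} measures the failure of \eqref{eq:cassels}. With $k$ as large as permitted we come close to the trivial bound.

\begin{corollary} \label{cas}
Let $P_N$ be the supremum of $\Delta(K)\Delta(K')/\Delta(K\times K')$ over all pairs of bodies whose dimensions add up to $N$. For some absolute $c>0$ and all large $N$,
\[
\exp\big(cN/(\log N)^3\big)\leq P_N\leq 2^N .
\]
\end{corollary}

\subsection{Linear forms}

Let $K\subseteq\Rm$ and $K'\subseteq\R^k$ be bodies. The Dirichlet constant of a real $m\times k$ matrix $X$ is
\[
\limsup_{Q\to\infty}\;Q^{k/m}\min\{|X\underline{q}-\underline{p}|_K:\ \underline{p}\in\Z^m,\ \underline{q}\in\Z^k,\ 0<|\underline{q}|_{K'}\leq Q\}.
\]
By~\cite[Theorem~1 and \S~3]{aw}, for $(m,k)\neq(1,1)$ these constants fill the interval $[0,\theta(K,K')]$, where
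\begin{equation} \label{eq:mat}
\theta(K,K')=\Delta(K\times K')^{-1/m}.
\end{equation}
The transposed problem of $k$ forms in $m$ variables has endpoint $\theta(K',K)=\Delta(K\times K')^{-1/k}$.

\begin{corollary} \label{forms}
Fix $k\geq1$ and a body $K'\subseteq\R^k$ with $\Delta(K')=1$. Let $K$ range over the bodies in $\Rm$ with $\Delta(K)=1$. Then, as $m\to\infty$,
\[
\sup_K\theta(K,K')=1+(k+o(1))\frac{\log m}{m},\qquad
m\ll_k\sup_K\theta(K',K)\ll_k m\log m .
\]
\end{corollary}

In particular, the spectrum of a single linear form in $m$ variables, which is $[0,1]$ for the maximum norm, has length $\gg m$ for other norms with the same critical determinant.

\section{Some remarks and an open problem} \label{remarks}

We first outline the proof of Theorem~\ref{B}(ii) for $k=1$. We take a random lattice $\Lambda\subseteq\Rm\times\R$ and project its points $(x,z)$ with $|z|<1$ to $\Rm$. The body $K$ is twice the Voronoi cell of the origin in the projected set, intersected with a ball. Then $\Lambda$ is admissible for $K\times I$. Now let $L$ be $K$-admissible. With respect to a suitable discrete Gaussian measure, all but an exponentially small part of $L$ lies close to projected points. This defines a partial homomorphism from $L$ to $\Lambda$. If $\det L$ is not too large, we show that it is essentially linear, and that its last coordinate has slope $O(m^{-1/2})$. Thus most of $L$ maps into a slab $|z|\ll m^{-1/2}$, and also very close to a hyperplane. In a random lattice each of these two conditions costs a factor $\sqrt m$, and this forces $\det L\gg m$.

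The use of Gaussian measures on lattices is due to Banaszczyk~\cite{ban1}. Their interplay with Voronoi cells is central to the work of Regev and Stephens-Davidowitz~\cite{rsd}, whose reverse Minkowski theorem we apply. Our linearization result, Proposition~\ref{lin}, is in the spirit of the linearity test of Blum, Luby and Rubinfeld~\cite{blr}. In our situation, however, the sum of two typical vectors is not typical. We therefore argue differently, with an almost closed differential form on a torus.

We do not remove the logarithm from the upper bound in Theorem~\ref{A}. It enters only through Theorem~\ref{ban} below. A linear bound for Khintchine's flatness constant, the subject of the very recent preprint~\cite{flat}, turns the proof in \S~\ref{upper} into the estimate $R_m\ll m$. Nothing in this paper depends on that. We also stress that our bodies are not explicit, and that the proof yields a very large $m_0$.

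Finally, a horizontal hyperplane cuts a lattice packing of $K\times I$ in a packing by translates of $K$, on average of the same density. This classical observation shows $R(K)=1$ whenever no packing by translates of $K$ is denser than the best lattice packing. By~\cite{via, ckmrv}, the Euclidean Dirichlet spectra in dimensions $8$ and $24$ are therefore $[0,\sqrt2]$ and $[0,2]$. In general dimension Theorem~\ref{B}(i) gives $R(K)\ll m$ for the ball.

\begin{problem}
Is $R(K)=1$ for the Euclidean ball in every dimension?
\end{problem}

\section{Proof of Theorem~\ref{B}: Upper bound} \label{upper}

From now on we do not underline vectors. We write $|.|$ and $\scp{.,.}$ for the Euclidean norm and scalar product, $B^{\circ}$ for the polar of a body $B$, and $L^{\ast}$ for the dual of a lattice $L$, taken inside the linear span of $L$.

\begin{theorem}[Banaszczyk] \label{ban}
Let $B\subseteq\R^N$ be a body, $N\geq2$, and let $\Lambda$ be a $B$-admissible lattice of full rank. Then $\Lambda^{\ast}+F\cdot B^{\circ}=\R^N$, where
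\[
F=F(B)=\min\{C_0N\log N,\ d(B)N/2\}
\]
and $C_0$ is an absolute constant.
\end{theorem}

The first bound is proved in~\cite{ban2}. The second is proved in~\cite{ban1} for the ball, and follows for general $B$ by comparison with an ellipsoid.

\begin{lemma} \label{step}
Every body $K$ satisfies $\Delta(K)\leq 3F(K\times I)\cdot\Delta(K\times I)$.
\end{lemma}

\begin{proof}
Let $K\subseteq\Rm$, let $B=K\times I$ and $F=F(B)$, and let $\Lambda$ be $B$-admissible of full rank. The norm with unit ball $B^{\circ}$ is $|\zeta|_{K^{\circ}}+|t|$. By Theorem~\ref{ban}, applied to the point $(0,2F)$, some $(\zeta,t)\in\Lambda^{\ast}$ satisfies $|\zeta|_{K^{\circ}}+|t-2F|\leq F$. Hence
\[
|\zeta|_{K^{\circ}}\leq t,\qquad 0<t\leq 3F .
\]
These inequalities survive division by a positive integer, so we may assume that $(\zeta,t)$ is primitive. Then $\Lambda\cap(\zeta,t)^{\perp}$ has determinant $|(\zeta,t)|\det\Lambda$. Its projection $L$ to $\Rm$ is a lattice of determinant $t\det\Lambda$.

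If $x\in L$ is interior to $K$, then its preimage $(x,z)$ has $|z|=|\scp{\zeta,x}|/t<1$. So $(x,z)$ is interior to $B$, and $x=0$. Thus $L$ is $K$-admissible and $\Delta(K)\leq3F\det\Lambda$.
\end{proof}

Apply the lemma to $K,K\times I,\ldots,K\times I^{k-1}$. For $j\leq k$, the body $K\times I^j$ has dimension at most $2m$ and satisfies $d(K\times I^j)\leq\sqrt{d(K)^2+k}$. Claim (i) of Theorem~\ref{B} follows.

\section{Proof of Theorem~\ref{B}: Lower bound} \label{lower}

In this section and the next, $m$ is sufficiently large and $1\leq k\leq m/(\log m)^4$. We call a quantity \emph{negligible} if it is
\[
O\big(\exp(-\gamma m/(\log m)^2)\big)
\]
for some absolute $\gamma>0$. Since $m^k\leq\exp(m/(\log m)^3)$, a negligible quantity remains so when it is multiplied by $m^{O(k)}$ or raised to a fixed positive power. Lattices need not have full rank, and $\det\{0\}=1$.

\subsection{Gaussian preliminaries} \label{gauss}

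For $s>0$ let $\rho_s(x)=\exp(-\pi|x|^2/s^2)$ and $\rho_s(A)=\sum_{x\in A}\rho_s(x)$. Put
\[
r=\sqrt{m/(2\pi)},\qquad \beta(\nu)=\nu e^{(1-\nu^2)/2}.
\]
Note that $\beta(\nu)<1$ for all positive $\nu\neq1$. If $L\subseteq\Rm$ is a lattice of rank $n$ and $t$ lies in its span, Poisson summation reads
\begin{equation} \label{eq:poisson}
\rho_s(L-t)=\frac{s^n}{\det L}\sum_{\zeta\in L^{\ast}}\rho_{1/s}(\zeta)e^{2\pi i\scp{\zeta,t}} .
\end{equation}
As in~\cite{ban1}, this implies that for all $w\in\Rm$ and $\nu\geq1$
\begin{equation} \label{eq:basic}
\rho_s(L-w)\leq\rho_s(L),\qquad \rho_s(L)\geq\frac{s^n}{\det L},\qquad \rho_{\nu s}(L)\leq\nu^n\rho_s(L).
\end{equation}
We have $\rho_s(y)\leq e^{m(1-\nu^2)/2}\rho_{\nu s}(y)$ if $\nu\geq1$ and $|y|\geq\nu sr$, and also if $\nu\leq1$ and $|y|\leq\nu sr$. Summing, respectively integrating, we get
\begin{align}
\rho_s(\{y\in L:|y|\geq\nu sr\})&\leq\beta(\nu)^m\rho_s(L), &&\nu\geq1, \label{eq:tail}\\
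\int_{x\in\Rm,\ |x|\leq\nu sr}\rho_s(x)\,dx&\leq(s\beta(\nu))^m, &&\nu\leq1. \label{eq:head}
\end{align}
Moreover, since $\rho_{1/2}\geq e^{-m/2}$ on the ball of radius $r/2$, for any $N$ we have
\begin{equation} \label{eq:ball}
\vol\{x\in\R^N:|x|\leq r/2\}\leq2^{-N}e^{m/2}.
\end{equation}

We now fix absolute constants. Choose $\sigma\in(1,1.1)$ so close to $1$ that $\alpha=\sqrt{\sigma^4-1/100}$ satisfies $\alpha<\sigma$ and $\sigma\beta(\alpha/\sigma)<1$. This is possible because both inequalities hold at $\sigma=1$. Then choose $\kappa\in(0,1)$ with
\begin{equation} \label{eq:kappa}
\sigma\beta(\alpha/\sigma)\leq e^{-3\kappa},\qquad \beta(\sigma)\leq e^{-2\kappa},
\end{equation}
and put $\eta=\kappa/200$.

\subsection{Construction of the body $K$} \label{constr}

We write points of $\Rm\times\R^k$ as $(x,z)$, and let $J(x,z)=(x,\sqrt m\,z)$. For a lattice $\Lambda\subseteq\R^{m+k}$ put
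\[
\mathcal{D}=\{(x,z)\in\Lambda\setminus\{0\}:|z|_{\infty}<1\},\qquad \Gamma=J\Lambda .
\]

\begin{lemma} \label{random}
There is a lattice $\Lambda\subseteq\R^{m+k}$ of full rank and determinant $2^{k+4}$ with the following properties.
\begin{itemize}
\item[(L1)] $\sum_{(x,z)\in\mathcal{D}}\rho_1(x)\leq1/2$.
\item[(L2)] $\sum_{(x,z)\in\mathcal{D},\,|x|\leq\alpha r}\rho_{\sigma}(x)\leq e^{-2\kappa m}$.
\item[(L3)] No non-zero point of $\Lambda$ satisfies $|x|\leq r/2$ and $|z|_{\infty}\leq3$.
\item[(L4)] All non-zero $\zeta\in\Gamma^{\ast}$ have $|\zeta|>r/2$, and $\rho_{1/\sqrt{\sigma}}(\Gamma^{\ast}\setminus\{0\})\leq m^{-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\Lambda$ according to the invariant probability measure on lattices of determinant $2^{k+4}$. Then $\Gamma^{\ast}$ also has the invariant distribution, with determinant $2^{-k-4}m^{-k/2}$. By Siegel's mean value theorem~\cite{siegel}, the expected sum of a non-negative function over the non-zero points of such a random lattice is its integral divided by the determinant.

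We combine this with Markov's inequality. Property (L1) fails with probability at most $1/8$. By \eqref{eq:head} and \eqref{eq:kappa}, property (L2) fails with probability at most $e^{-\kappa m}$. By \eqref{eq:ball}, property (L3) and the first part of (L4) fail with probability at most $m^{O(k)}(\sqrt e/2)^m$. The second part of (L4) fails with probability at most $m^{O(k)}\sigma^{-m/2}$. The sum of these bounds is less than $1$.
\end{proof}

Fix such a lattice and define
\[
K=\{y\in\Rm:\ |y|\leq2r,\ \ \scp{y,x}\leq|x|^2\ \text{ for all }(x,z)\in\mathcal{D}\}.
\]
This set is convex, compact and symmetric. By (L3), every $(x,z)\in\mathcal{D}$ has $|x|>r/2$. So $K$ contains the ball of radius $r/2$, and $d(K)\leq4$. For $(x,z)\in\mathcal{D}$ the point $x$ lies on the boundary of one of the defining half-spaces, so it is not interior to $K$. Thus $\Lambda$ is admissible for $K\times I^k$, and
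\begin{equation} \label{eq:cyl}
\Delta(K\times I^k)\leq2^{k+4}.
\end{equation}
It remains to prove $\Delta(K)\geq(cm/\sqrt k)^k$. We will need that $\Gamma$ has little mass near any subspace of codimension $k$.

\begin{lemma} \label{slab}
There is an absolute $c_1\in(0,1)$ such that every linear subspace $V\subseteq\R^{m+k}$ of dimension at most $m$ satisfies
\[
\rho_{\sigma}(\{v\in\Gamma:\dist(v,V)\leq1/m\})\leq\sigma^m\big(c_1m/\sqrt k\big)^{-k}.
\]
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_k$ be orthonormal vectors orthogonal to $V$. Define $b$ and $c_1$ by
\[
b=\frac{(1-\sigma^{-1/2})\,r}{2\sqrt k}=c_1\sqrt{m/k},
\]
and consider the non-negative Schwartz function
\[
W(v)=\rho_{\sigma}(v)\prod_{j=1}^k\Big(\frac{\sin\pi b\scp{v,e_j}}{\pi b\scp{v,e_j}}\Big)^2 .
\]
If $\dist(v,V)\leq1/m$, the product is at least $1-\pi^2b^2/(3m^2)\geq1/2$. So the mass in question is at most $2\sum_{v\in\Gamma}W(v)$.

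The product is the Fourier transform of a probability measure $\mu$ on the cube $\{\sum s_je_j:|s_j|\leq b\}$, whose density on that cube is at most $b^{-k}$. Hence
\[
\widehat{W}(\zeta)=\sigma^{m+k}\int\rho_{1/\sigma}(\zeta-s)\,d\mu(s),\qquad \widehat{W}(0)\leq\sigma^mb^{-k}.
\]
Let $\zeta\in\Gamma^{\ast}$ be non-zero and let $s$ lie in the cube. By (L4) we have $|s|\leq b\sqrt k\leq(1-\sigma^{-1/2})|\zeta|$. Thus $|\zeta-s|\geq|\zeta|/\sqrt{\sigma}$ and $\widehat{W}(\zeta)\leq\sigma^{m+k}\rho_{1/\sqrt{\sigma}}(\zeta)$. Poisson summation and (L4) give
\[
2\sum_{v\in\Gamma}W(v)\leq\frac{2(\sigma^mb^{-k}+\sigma^{m+k}m^{-k})}{2^{k+4}m^{k/2}}\leq\sigma^m(b\sqrt m)^{-k},
\]
where we used $\sigma/m\leq1/b$. This is the claim.
\end{proof}

\subsection{Admissible lattices follow $\Lambda$} \label{follow}

Call $y\in\Rm$ \emph{good} if there is $(x,z)\in\mathcal{D}\cup\{0\}$ with
\[
|x|\leq|y|,\qquad |y-x|\leq r/10 .
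\]
By (L3) this point is unique, and we denote it by $\varphi(y)$. In particular $0$ is good. Again by (L3),
\begin{equation} \label{eq:add}
\varphi(y+y')=\varphi(y)+\varphi(y')\qquad\text{if } y,\ y',\ y+y' \text{ are good},
\end{equation}
because the difference of the two sides is a point of $\Lambda$ with $|x|\leq3r/10$ and $|z|_{\infty}<3$.

\begin{lemma} \label{good}
Let $L\subseteq\Rm$ be a $K$-admissible lattice of any rank, and let $\G$ be the set of its good points. Then $\varphi$ is injective on $\G$, and
\[
\rho_1(L)\leq3,\qquad \det L\geq1/3,\qquad \rho_{\sigma}(L\setminus\G)\leq e^{-\kappa m}\rho_{\sigma}(L).
\]
\end{lemma}

\begin{proof}
Two good points with the same image are at distance at most $r/5$. Distinct points of $L$ are at distance at least $r/2$. This gives injectivity.

Let $y\in L$ with $0<|y|<2r$. Only finitely many of the half-spaces defining $K$ cut the ball of radius $2r$, and $y$ is not interior to $K$. So some $(x,z)\in\mathcal{D}$ satisfies $\scp{y,x}\geq|x|^2$. This means
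\begin{equation} \label{eq:obtuse}
|y|^2\geq|x|^2+|y-x|^2,\qquad\text{so that}\qquad\rho_s(y)\leq\rho_s(x)\rho_s(y-x)\quad(s>0).
\end{equation}
For fixed $x$, the sum of $\rho_s(y-x)$ over $y\in L$ is at most $\rho_s(L)$, by \eqref{eq:basic}. Take $s=1$, and treat the points with $|y|\geq2r$ by \eqref{eq:tail}. Then (L1) yields
\[
\rho_1(L)-1\leq\tfrac12\rho_1(L)+\beta(2)^m\rho_1(L).
\]
Hence $\rho_1(L)\leq3$, and $\det L\geq1/3$ follows from \eqref{eq:basic}.

Now let $y\in L\setminus\G$ with $|y|<\sigma^2r$. The point $x$ in \eqref{eq:obtuse} has $|x|\leq|y|$. As $y$ is not good, we must have $|y-x|>r/10$, and then \eqref{eq:obtuse} gives $|x|\leq\alpha r$. Summing as before, now with $s=\sigma$, we get from (L2), \eqref{eq:tail} and \eqref{eq:kappa} that
\[
\rho_{\sigma}(L\setminus\G)\leq\big(e^{-2\kappa m}+\beta(\sigma)^m\big)\rho_{\sigma}(L)\leq e^{-\kappa m}\rho_{\sigma}(L).\qedhere
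\]
\end{proof}

\subsection{Linearization and end of the proof} \label{end}

The next result turns \eqref{eq:add} into linearity. It does not involve $K$ or $\Lambda$, and we prove it in \S~\ref{linproof}.

\begin{proposition} \label{lin}
Let $L\subseteq\Rm$ be a lattice of rank $n\geq1$ with span $E$, and let $\G\subseteq L$. Assume
\begin{itemize}
\item[(P1)] $\rho_1(L)\leq3$ and $\det L\leq m^k$,
\item[(P2)] $\det M\geq2^{-\rank M}$ for every sublattice $M\subseteq L^{\ast}$,
\item[(P3)] $\rho_{\sigma}(L\setminus\G)\leq e^{-\kappa m}\rho_{\sigma}(L)$.
\end{itemize}
Then there is a random point $Y$ of $L$ with the following properties.
\begin{itemize}
\item[(C1)] For all $A\subseteq L$ and $v\in E$,
\[
\Pb(Y\in A)^2\leq\sigma^{-n}\det(L)\,\rho_{\sigma}(A),\qquad \Ex\scp{Y,v}^2\leq|v|^2 .
\]
\item[(C2)] Let $\phi:L\to\R$ satisfy $|\phi(y)|\leq1+|y|$, and $\phi(y+y')=\phi(y)+\phi(y')$ whenever $y,y',y+y'\in\G$. Then there is $\ell\in E$ such that $\Ex|\phi(Y)-\scp{\ell,Y}|$ is negligible.
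\item[(C3)] If in addition $|\phi|\leq1$, then the vector in (C2) can be chosen with $|\ell|\leq3/(\eta\sqrt m)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
Let $L_0$ be a $K$-admissible lattice of rank $m$ and determinant $T$. We want to show $T\geq(c_2m/\sqrt k)^k$ for an absolute $c_2\in(0,1)$. We may assume $T\leq m^k$.

\underline{Step 1}: Passing to a sublattice. Among all sublattices of $L_0$ choose $L$ that minimizes $2^{m-\rank L}\det L$. Let $n$ be its rank and $E$ its span. Then $2^{m-n}\det L\leq T$. As $\det L\geq1/3$ by Lemma~\ref{good}, we get $m-n\leq\log_2(3m^k)$, so $n\geq1$. Since $\sigma<2$, we also get
\begin{equation} \label{eq:T}
\frac{\sigma^n}{\det L}\geq\frac{\sigma^m}{T}.
\end{equation}
If $M\subseteq L^{\ast}$ is a primitive sublattice of rank $j$, then $L\cap M^{\perp}$ has rank $n-j$ and determinant $\det L\cdot\det M$. Minimality gives $\det M\geq2^{-j}$, and (P2) follows. Let $\G$ be the set of good points of $L$. By Lemma~\ref{good}, (P1) and (P3) hold as well.

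\underline{Step 2}: Linearizing $\varphi$. Extend $\varphi$ from $\G$ to $L$ by zero. The first $m$ coordinates of $\varphi(y)$ are bounded by $|y|$, and the last $k$ by $1$. By \eqref{eq:add} we can apply Proposition~\ref{lin} to each coordinate. We obtain a linear map
\[
\Phi=(\Phi',\Phi''):E\to\Rm\times\R^k
\]
such that $\Ex|\varphi(Y)-\Phi(Y)|$ is negligible. By (C1) and (C3) we have $\Ex|\Phi''(Y)|^2\leq9k/(\eta^2m)$. Put
\[
A=\Big\{y\in\G:\ |\varphi(y)-\Phi(y)|\leq m^{-2},\ \ |\Phi''(y)|\leq\frac{6\sqrt k}{\eta\sqrt m}\Big\}.
\]
Since $\rho_{\sigma}(L)\leq3\sigma^n$, (C1) and (P3) give $\Pb(Y\notin\G)^2\leq3m^ke^{-\kappa m}$. By Markov's inequality, $Y$ violates the first inequality in the definition of $A$ with negligible probability, and the second with probability at most $1/4$. So $\Pb(Y\in A)\geq1/2$. From (C1) and \eqref{eq:T} we infer
\begin{equation} \label{eq:big}
\rho_{\sigma}(A)\geq\frac{\sigma^m}{4T}.
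\end{equation}

\underline{Step 3}: Counting in $\Gamma$. The map $y\mapsto J\varphi(y)$ is injective from $A$ to $\Gamma$. Its image lies within distance $\sqrt m\cdot m^{-2}\leq1/m$ of the subspace $V=J\Phi(E)$, which has dimension at most $m$. For $y\in A$ and $\varphi(y)=(x,z)$ we have $|x|\leq|y|$ and $\sqrt m\,|z|\leq7\sqrt k/\eta$. Hence
\[
\rho_{\sigma}(y)\leq e^{49\pi k/\eta^2}\rho_{\sigma}(J\varphi(y)).
\]
Summing over $A$, and using \eqref{eq:big} and Lemma~\ref{slab}, we arrive at
\[
\frac{\sigma^m}{4T}\leq e^{49\pi k/\eta^2}\,\sigma^m\big(c_1m/\sqrt k\big)^{-k}.
\]
Thus $T\geq(c_2m/\sqrt k)^k$ with $c_2=c_1e^{-49\pi/\eta^2}/4$. Together with \eqref{eq:cyl} this proves the claim, with $c=c_2/32$.
\end{proof}

\section{Proof of Proposition~\ref{lin}} \label{linproof}

\subsection{The random point $Y$ and proof of (C1)} \label{cloud}

Let $\T=E/L$. Integrals over $\T$ refer to the Haar probability measure. Put $\tau=\sigma/\sqrt2$, and let $\gamma_s$ be the Gaussian measure on $E$ with density $s^{-n}\rho_s$. For $t\in E$ define
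\[
\mu_t(u)=\frac{\rho_{\tau}(u-t)}{\rho_{\tau}(L-t)}\quad(u\in L),\qquad f(t)=\frac{\det L}{\tau^n}\,\rho_{\tau}(L-t).
\]
Thus $\mu_t$ is a probability measure on $L$, and $f$ is the density of the image of $\gamma_{\tau}$ in $\T$.

For $A\subseteq L$ and $w\in E$, let $p_A(t,w)$ be the probability that $u'-u\in A$, where $u\sim\mu_t$ and $u'\sim\mu_{t+w}$ are independent. This function is $L$-periodic in $t$. Unfold the sum over $u$ and use
\[
\int_E\rho_{\tau}(t)\rho_{\tau}(y-t)\,dt=(\tau/\sqrt2)^n\rho_{\sigma}(y).
\]
This gives the identity
\begin{equation} \label{eq:unfold}
\int_{\T}f(t)f(t+w)\,p_A(t,w)\,dt=\sigma^{-n}\det(L)\,\rho_{\sigma}(A-w).
\end{equation}
By (P1) and \eqref{eq:basic} we have $\rho_{\sigma}(L)\leq3\sigma^n$. So the case $A=L$, $w=0$ yields
\begin{equation} \label{eq:L2}
\int_{\T}f^2\leq3m^k .
\end{equation}

Choose $t$ in a fundamental domain of $L$, distributed with density $f$ on $\T$. Given $t$, choose $u_1,u_2,u_3$ independently according to $\mu_t$, and put
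\begin{equation} \label{eq:Y}
g=t-u_3,\qquad g'=t-u_2,\qquad Y=u_2-u_3=g-g'.
\end{equation}
By unfolding, both $g$ and $g'$ have law $\gamma_{\tau}$, whose covariance is $\tau^2/(2\pi)$ times the identity. Hence $\Ex\scp{Y,v}^2\leq(\sigma^2/\pi)|v|^2\leq|v|^2$. Since $p_A\leq1$, the Cauchy--Schwarz inequality gives
\[
\Pb(Y\in A)^2=\Big(\int_{\T}f(t)p_A(t,0)\,dt\Big)^2\leq\int_{\T}f(t)^2p_A(t,0)\,dt .
\]
Now (C1) follows from \eqref{eq:unfold}.

\subsection{The defect of additivity} \label{defect}

We first record moment bounds. As $\tau^{-2}=2\sigma^{-2}$, for $u\sim\mu_t$ we have
\begin{equation} \label{eq:expmom}
\Ex\exp(\pi|u-t|^2/\sigma^2)=\frac{\rho_{\sigma}(L-t)}{\rho_{\tau}(L-t)}\leq\frac{3\sigma^n}{\rho_{\tau}(L-t)} .
\end{equation}
By (P2), non-zero vectors of $L^{\ast}$ have length at least $1/2$. So every $t\in E$ is within distance $m$ of $L$, by the Euclidean case of Theorem~\ref{ban} (or trivially if $n=1$). Therefore the right hand side of \eqref{eq:expmom} is at most $e^{7m^2}$. This implies
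\begin{equation} \label{eq:mom}
\Ex|u-t|^4\ll m^4\qquad(u\sim\mu_t),\quad\text{uniformly in } t\in E .
\end{equation}

\begin{lemma} \label{flat}
The set of $t\in\T$ with $f(t)<e^{-\kappa m/8}$ has negligible measure.
\end{lemma}

\begin{proof}
Let $S=\{t\in\T:f(t)\geq1/2\}$, and write $|S|$ for its measure. Since $\int_Sf\geq1/2$, estimate \eqref{eq:L2} gives $|S|\geq1/(12m^k)$.

Let $t\in S$ and $u\sim\mu_t$. The right hand side of \eqref{eq:expmom} is at most $6\cdot2^{m/2}m^k\leq2^m$, so $\Ex|u-t|^2\leq m$ by Jensen's inequality. For $|v|\leq\eta\sqrt m$, another application of Jensen's inequality shows
\[
\frac{f(t+v)}{f(t)}=\Ex\exp\Big(\frac{\pi}{\tau^2}\big(2\scp{u-t,v}-|v|^2\big)\Big)\geq e^{-6\pi\eta m}.
\]
As $6\pi\eta<\kappa/10$, we get $f(t+v)\geq e^{-\kappa m/8}$. So the set $S'$ in the statement has distance at least $\eta\sqrt m$ from $S$.

The reverse Minkowski theorem~\cite{rsd} states that if all sublattices of a lattice $M$ of rank $n$ have determinant at least $1$, then $\rho_{1/a}(M)\leq3/2$ for $a=10(\log n+2)$. By (P2) it applies to $M=2L^{\ast}$. Hence $\rho_{1/s}(L^{\ast})\leq3/2$ for $s=20(\log m+2)$. By \eqref{eq:poisson}, the image of $\gamma_s$ in $\T$ has density at least $1/2$ everywhere.

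By Gaussian concentration~\cite{maurey}, two sets $U,U'\subseteq E$ at distance $\delta$ satisfy
\[
\gamma_s(U)\gamma_s(U')\leq\exp\big(-\pi\delta^2/(2s^2)\big).
\]
Apply this to the preimages of $S$ and $S'$ in $E$. We obtain
\[
|S|\cdot|S'|\leq4\exp\big(-\pi\eta^2m/(2s^2)\big),
\]
so $|S'|$ is negligible.
\end{proof}

Let $\phi$ be as in (C2). For $u_1,u_2,u_3\in L$ define
\[
\mathfrak{d}=\mathfrak{d}(u_1,u_2,u_3)=\phi(u_1-u_3)-\phi(u_2-u_3)-\phi(u_1-u_2).
\]
It vanishes if the three differences lie in $\G$. For $t,w\in E$ put
\[
D(t,w)=(\Ex\,\mathfrak{d}^2)^{1/2},\qquad u_1,u_2\sim\mu_{t+w},\quad u_3\sim\mu_t\quad\text{independent}.
\]
This function is $L$-periodic in $t$.

\begin{lemma} \label{small}
The integral $\int_{\T}D(t,w)^2\,dt$ is negligible, uniformly for $|w|\leq\eta\sqrt m$. The integral $\int_{\T}f(t)D(t,0)\,dt$ is negligible as well.
\end{lemma}

\begin{proof}
Let $\mathcal{B}=L\setminus\G$. We have
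\[
\rho_{\sigma}(y-w)^2=\rho_{\sigma}(y)\rho_{\sigma}(y-2w)e^{2\pi|w|^2/\sigma^2}.
\]
By Cauchy--Schwarz, (P3) and \eqref{eq:basic},
\[
\rho_{\sigma}(\mathcal{B}-w)\leq e^{\pi\eta^2m}\rho_{\sigma}(\mathcal{B})^{1/2}\rho_{\sigma}(L)^{1/2}\leq3\sigma^ne^{-3\kappa m/8}.
\]
By Lemma~\ref{flat} we have $f(t)f(t+w)\geq e^{-\kappa m/4}$ outside a set of negligible measure. By \eqref{eq:unfold}, the integral of $p_{\mathcal{B}}(t,w)$ outside that set is at most $3m^ke^{-\kappa m/8}$. So $\int_{\T}p_{\mathcal{B}}(t,w)\,dt$ is negligible.

The event $\mathfrak{d}\neq0$ has probability at most $2p_{\mathcal{B}}(t,w)+p_{\mathcal{B}}(t+w,0)$. Moreover $\Ex\,\mathfrak{d}^4\ll m^4$ by \eqref{eq:mom} and the growth condition on $\phi$. Hence
\[
D(t,w)^2\ll m^2\big(2p_{\mathcal{B}}(t,w)+p_{\mathcal{B}}(t+w,0)\big)^{1/2}.
\]
Integrating and using Jensen's inequality gives the first claim. The second follows from the first by Cauchy--Schwarz and \eqref{eq:L2}.
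\end{proof}

\subsection{An almost closed form} \label{form}

Put $\lambda=2\pi/\tau^2$, and let $\bar u$ be the mean of $\mu_t$. Direct differentiation gives
\begin{equation} \label{eq:score}
\nabla_t\,\mu_t(u)=\lambda\,\mu_t(u)(u-\bar u).
\end{equation}
So for any function $Z:L\to\R$ of polynomial growth, and independent $u_1,u_2\sim\mu_t$,
\begin{equation} \label{eq:grad}
\nabla_t\sum_{u\in L}\mu_t(u)Z(u)=\frac{\lambda}{2}\,\Ex\big[(Z(u_1)-Z(u_2))(u_1-u_2)\big].
\end{equation}
This suggests the definition
\[
\omega(t)=\frac{\lambda}{2}\,\Ex\big[\phi(u_1-u_2)(u_1-u_2)\big],\qquad \ell=\int_{\T}\omega(t)\,dt .
\]
The vector field $\omega:E\to E$ is smooth and $L$-periodic.

\begin{lemma} \label{hodge}
There is a smooth $L$-periodic function $H:E\to\R$ such that $\int_{\T}|\omega-\ell-\nabla H|^2$ is negligible.
\end{lemma}

\begin{proof}
Use orthonormal coordinates on $E$. Let $u_1,u_2,u_3\sim\mu_t$ be independent, and put $a=u_1-\bar u$ and $a'=u_2-\bar u$. By \eqref{eq:score},
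\[
\partial_j\omega_i=\frac{\lambda^2}{2}\,\Ex\big[\phi(u_1-u_2)(a_i-a'_i)(a_j+a'_j)\big],
\]
and therefore
\[
\partial_j\omega_i-\partial_i\omega_j=\lambda^2\,\Ex\big[\phi(u_1-u_2)(a_ia'_j-a_ja'_i)\big].
\]
Insert $\phi(u_1-u_2)=\phi(u_1-u_3)-\phi(u_2-u_3)-\mathfrak{d}$. The first term contributes zero, because $a'$ has mean zero and is independent of $(u_1,u_3)$. The second contributes zero by symmetry. By Cauchy--Schwarz and \eqref{eq:mom} we conclude
\[
|\partial_j\omega_i(t)-\partial_i\omega_j(t)|\ll m^2D(t,0).
\]

Expand $\omega$ in a Fourier series, with constant term $\ell$. For non-zero $\zeta\in L^{\ast}$, split the coefficient $\widehat{\omega}(\zeta)$ into a multiple of $\zeta$ and a vector $\widehat{\omega}(\zeta)^{\perp}$ orthogonal to $\zeta$. The multiples of $\zeta$ are the Fourier coefficients of $\nabla H$ for a smooth real periodic function $H$. Since $|\zeta|\geq1/2$, Parseval's identity gives
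\[
\int_{\T}|\omega-\ell-\nabla H|^2=\sum_{\zeta\neq0}|\widehat{\omega}(\zeta)^{\perp}|^2
\leq\sum_{\zeta\neq0}4\pi^2|\zeta|^2|\widehat{\omega}(\zeta)^{\perp}|^2
=\sum_{i<j}\int_{\T}|\partial_j\omega_i-\partial_i\omega_j|^2 .
\]
The right hand side is $O(m^6\int_{\T}D(t,0)^2\,dt)$, which is negligible by Lemma~\ref{small}.
\end{proof}

\subsection{Proof of (C2) and (C3)} \label{final}

Proof of (C2): On $E$ define the smooth functions
\[
h(t)=\sum_{u\in L}\mu_t(u)\phi(u),\qquad G(t)=h(t)-\scp{\ell,t}-H(t).
\]
By \eqref{eq:mom} and \eqref{eq:grad}, they and their gradients grow at most linearly. Let $t,u_1,u_2,u_3,g,g',Y$ be the random variables from \eqref{eq:Y}. Given $t$ and $u_3$, the points $u_1-u_3$ and $u_2-u_3$ are independent with law $\mu_g$. Moreover $\omega(g)=\omega(t)$. So \eqref{eq:grad} yields
\[
\nabla h(g)-\omega(g)=\frac{\lambda}{2}\,\Ex\big[\mathfrak{d}\cdot(u_1-u_2)\,\big|\,t,u_3\big].
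\]
Consequently
\[
\Ex|\nabla G(g)|\ll m\int_{\T}f(t)D(t,0)\,dt+\int_{\T}f\cdot|\omega-\ell-\nabla H| .
\]
This is negligible by Lemma~\ref{small}, Lemma~\ref{hodge} and \eqref{eq:L2}.

The Gaussian Poincar\'e inequality in $L^1$, see~\cite{pisier}, gives
\[
\Ex|G(g)-\Ex G(g)|\ll\Ex|\nabla G(g)|,
\]
with a constant independent of the dimension. As $g'$ has the same law as $g$, it follows that $\Ex|G(g)-G(g')|$ is negligible. Since $H$ is periodic and $g-g'=Y\in L$, we have
\[
G(g)-G(g')=h(g)-h(g')-\scp{\ell,Y}.
\]
On the other hand,
\[
h(g)-h(g')-\phi(Y)=\Ex\big[\phi(u_1-u_3)-\phi(u_1-u_2)-\phi(u_2-u_3)\,\big|\,t,u_2,u_3\big].
\]
The expression in brackets is $\mathfrak{d}$. So the left hand side has mean absolute value at most $\int_{\T}f(t)D(t,0)\,dt$, which is negligible. Combining the last two displays proves (C2).

\smallskip

Proof of (C3): Assume $|\phi|\leq1$. For $w\in E$ put
\[
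\Psi(w)=\int_{\T}\ \sum_{u,u'\in L}\mu_t(u)\mu_{t+w}(u')\,\phi(u'-u)\,dt .
\]
Then $|\Psi|\leq1$. Differentiate by means of \eqref{eq:grad}, and subtract $\ell=\int_{\T}\omega(t+w)\,dt$. With independent $u_1,u_2\sim\mu_{t+w}$ and $u_3\sim\mu_t$, we find
\[
\nabla\Psi(w)-\ell=\frac{\lambda}{2}\int_{\T}\Ex\big[\mathfrak{d}\cdot(u_1-u_2)\big]\,dt .
\]
The norm of the right hand side is $O(m\int_{\T}D(t,w)\,dt)$. By Lemma~\ref{small} this is negligible, uniformly for $|w|\leq\eta\sqrt m$. If $\ell\neq0$, integrate along the segment from $0$ to $w=\eta\sqrt m\,\ell/|\ell|$. This gives
\[
\eta\sqrt m\,|\ell|\leq\Psi(w)-\Psi(0)+1\leq3,
\]
which is (C3). The proof of Proposition~\ref{lin}, and with it that of Theorem~\ref{B}, is complete.

\section{Proof of Theorem~\ref{A} and the corollaries} \label{cors}

\begin{proof}[Proof of Theorem~\ref{A}]
The ratio $R(K)$ is invariant under invertible linear maps. It is continuous, because $K\subseteq K_1\subseteq(1+\varepsilon)K$ implies that both critical determinants change by a factor between $1$ and $(1+\varepsilon)^m$. The space of bodies in $\Rm$ modulo linear maps is compact and connected, and $R(I^m)=1$. So the values of $R$ form an interval $[1,R_m]$.

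For $k=1$, Theorem~\ref{B}(i) gives $R(K)\ll m\log m$ in general and $R(K)\ll m$ if $d(K)\leq4$. For large $m$, Theorem~\ref{B}(ii) gives a body with $d(K)\leq4$ and $R(K)\gg m$. For bounded $m$ it suffices to note that $R(K)\geq1$ for the ball.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{spec}]
Every body can be scaled to $\Delta(K)=1$ without changing $R(K)$. By \eqref{eq:aw} and \eqref{eq:dani} we then have $\mathbb{D}_m(K)=[0,R(K)^{1/m}]$. So the claim holds with $\theta_m=R_m^{1/m}$, and Theorem~\ref{A} gives $\log R_m=\log m+O(\log\log m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cas}]
Take $k=\lfloor N/(2(\log N)^4)\rfloor$, $m=N-k$ and $K'=I^k$. Theorem~\ref{B}(ii) gives $P_N\geq(c\sqrt m)^k$, which implies the lower bound. For the upper bound, the Minkowski--Hlawka theorem gives $\Delta(K)\Delta(K')\leq\vol(K\times K')$. Minkowski's convex body theorem gives $\vol(K\times K')\leq2^N\Delta(K\times K')$.
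\end{proof}

\begin{proof}[Proof of Corollary~\ref{forms}]
The ratio $\Delta(K)\Delta(K')/\Delta(K\times K')$ is unchanged when an invertible linear map is applied to either factor. By John's theorem, some linear image of $K'$ lies between $I^k$ and $kI^k$. So this ratio differs from $R^{(k)}(K)$ by a factor of at most $k^k$. Theorem~\ref{B} now shows, for $\Delta(K)=\Delta(K')=1$,
\[
m^k\ll_k\sup_K\ \Delta(K\times K')^{-1}\ll_k(m\log m)^k .
\]
In view of \eqref{eq:mat}, it remains to take $m$-th and $k$-th roots.
\end{proof}

\end{document}
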